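\documentclass{article}
\usepackage[left=3cm, top=2cm, right=3cm, bottom=3cm]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{remk}[thm]{Remark}
\numberwithin{equation}{section}
\newenvironment{claim}{\par\medskip\noindent\underline{Claim:}\space}{\par}
\newenvironment{claimproof}{\par\noindent\underline{Proof:}\space}{\hfill$\blacksquare$\par\medskip}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\ep}{\varepsilon}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\Prob}{\mathbb{P}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\PSL}{PSL}

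\begin{document}

\begin{center}
{\LARGE\bf Almost Common Covers: a Converse to\\[2mm] the Theorems of Leighton and Kahn--Markovic}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

\begin{abstract}
Leighton's Theorem and the Ehrenpreis Conjecture both turn a common universal cover into finite covers that agree, exactly for graphs and approximately for hyperbolic surfaces. We prove a converse for all non-elementary hyperbolic groups. If two such groups act geometrically on spaces of equal entropy, and finite-index subgroups of the first embed in the second with Lipschitz constants tending to 1, then both are uniform lattices, up to finite kernel, in a single locally compact group that carries both geometries. For free groups and surface groups this condition is also sufficient, and a measured form of the equivalence holds in general. As a consequence, among metric graphs, negatively curved surfaces and convex cocompact hyperbolic manifolds, the only spaces with almost common covers but no common finite cover are surfaces of constant curvature.
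\end{abstract}
\bigskip
\tableofcontents
\bigskip

\section{Introduction}

\begin{letterthm}(Leighton's Theorem)\\
Two finite connected graphs with isomorphic universal covers have isomorphic finite covers.
\end{letterthm}

This is the main result of \cite{Leighton}. Bass and Kulkarni recast it in terms of tree lattices \cite{BK}, and Shepherd, Gardam and Woodhouse proved a symmetry-restricted version \cite{Shepherd}. Its analogue for surfaces is the Ehrenpreis Conjecture, proved by Kahn and Markovic \cite{KM}: any two closed hyperbolic surfaces have finite covers that are arbitrarily close in the Teichm\"uller metric. Work on common covers has mostly run in the same direction as these two theorems, starting from a common model geometry and aiming for commensurability. See \cite{MSSW} for an overview, and \cite{Bowen} for an approximate result about free groups.

We ask what happens without the common universal cover. Do two metric graphs have finite covers that are close in Outer space? Does the Ehrenpreis Conjecture survive in variable curvature, or for Schottky groups? Entropy is an obstruction, but a rescaling removes it, and there is a great deal of freedom in choosing and marking the covers. In this paper we show that a common universal cover is nevertheless necessary, in a suitable coarse sense, for every hyperbolic group.

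A \emph{model} is a pair $(\G,X)$, where $\G$ is a non-elementary hyperbolic group acting properly and cocompactly by isometries on a proper geodesic space $X$ with basepoint $o$. We put $|\g|=d(o,\g o)$. The \emph{length} of $\g$ and the \emph{entropy} of the model are
$$\ell(\g)=\lim_{n\to\infty}\frac{|\g^n|}{n},\qquad h=\lim_{r\to\infty}\frac1r\log\#\{\g\mid|\g|\leq r\}.$$
Primes refer to a second model $(\G',X')$.

\begin{defn}
The \emph{virtual stretch factor} $\Lambda(X,X')$ is the infimum of the numbers $L$ for which there are a finite-index subgroup $\G_0\leqslant\G$ and an injective homomorphism $\varphi:\G_0\to\G'$ with $\ell'(\varphi\g)\leq L\,\ell(\g)$ for all $\g\in\G_0$. The two models are \emph{almost commensurable} if for every $\ep>0$ there is an isomorphism $\varphi$ between finite-index subgroups with $(1+\ep)^{-1}\ell\leq\ell'\circ\varphi\leq(1+\ep)\ell$.
\end{defn}

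Counting orbit points gives $\Lambda(X,X')\geq h/h'$. We rescale so that $h=h'$, and ask when $\Lambda(X,X')=1$. This holds for almost commensurable models, but it only demands an inequality in one direction, and it allows $\varphi(\G_0)$ to have infinite index.

\begin{defn}\label{defn:envelope}
A \emph{common envelope} for two models is a second countable locally compact group $G$ with a left-invariant metric $D$, and homomorphisms $\iota:\G\to G$ and $\iota':\G'\to G$ with cocompact images, such that
\begin{enumerate}[(1)]
\item a subset of $G$ is $D$-bounded if and only if it is relatively compact, and
\item the functions $D(1,\iota\g)-|\g|$ on $\G$ and $D(1,\iota'\g')-|\g'|'$ on $\G'$ are bounded.
\end{enumerate}
We do not ask $D$ to induce the topology of $G$.
\end{defn}

The maps $\iota,\iota'$ then have finite kernels and their images are uniform lattices. If $X=X'$ then $\Isom(X)$ is a common envelope, so this is a coarse form of having the same universal cover. Our main theorem is the following.

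\begin{letterthm}(Virtual Entropy Rigidity)\label{thm:main}\\
If two models have equal entropy and $\Lambda(X,X')=1$, then they have a common envelope.
\end{letterthm}

For a single isomorphism that preserves lengths exactly, the two metrics differ by a bounded amount. This is the coarse form of marked length spectrum rigidity; see \cite{Furman02,CT,Reyes}. There are quantitative versions for a fixed group, such as \cite{Butt,CR}. The difficulty in Theorem \ref{thm:main} is that the group $\G_0$ and the marking $\varphi$ change with $\ep$, so every estimate has to be independent of both. Commensurations of geometrically rigid groups have recently been studied from a related point of view in \cite{LKM}, through their average distortion.

In the settings of Leighton and Kahn--Markovic, the common envelope is the only obstruction.

\begin{letterthm}(Leighton--Ehrenpreis Theorem)\label{thm:LE}\\
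Suppose that two models have equal entropy, and that $\G$ is virtually free or virtually a closed surface group. Then the following are equivalent.
\begin{enumerate}[(1)]
\item $\Lambda(X,X')=1$.
\item The models have a common envelope.
\item The models are almost commensurable.
\end{enumerate}
\end{letterthm}

The implication (2)$\Rightarrow$(3) comes from the Symmetry-restricted Leighton's Theorem for free groups, and from the theorem of Kahn and Markovic for surface groups. For the classical examples we get a complete answer. A compact space is regarded as a model through its universal cover, and covering maps are local isometries.

\begin{letterthm}(Almost Common Covers)\label{thm:classical}\\
Let $M$ and $M'$ have non-elementary fundamental groups and equal entropy. Suppose they are both finite metric graphs without leaves, or both closed negatively curved surfaces, or both convex cores of convex cocompact real hyperbolic manifolds. Then $\Lambda(M,M')=1$ if and only if either $M$ and $M'$ have a common finite cover, or they are closed surfaces of the same constant curvature.
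\end{letterthm}

So the Ehrenpreis Conjecture has no analogue in Outer space, in variable curvature, or for Schottky and quasi-Fuchsian groups. The implication (2)$\Rightarrow$(1) of Theorem \ref{thm:LE} cannot hold for all hyperbolic groups, since incommensurable closed hyperbolic 3-manifolds have the common envelope $\Isom(\Hy^3)$. It does hold in general once finite covers are replaced by invariant random maps, which are defined in Section \ref{sec:models}. An \emph{$(L,C)$-map} is a map $F:\G\to\G'$ such that $d'(Fx,Fy)\leq Ld(x,y)+C$ and every fibre has at most $C$ elements.

\begin{letterthm}(Measured Version)\label{thm:measured}\\
For any two models of equal entropy, the following are equivalent.
\begin{enumerate}[(1)]
\item The models have a common envelope.
\item There is an invariant random rough isometry $\G\to\G'$.
\item For every $\ep>0$ there is an invariant random $(1+\ep,C_\ep)$-map $\G\to\G'$, for some $C_\ep$.
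\end{enumerate}
\end{letterthm}

Rough isometries of universal covers, with no invariance assumption, are studied in \cite{KLS}. They are too weak for our purposes.

\begin{exmp}
Let $T$ be the 3-regular tree with edges of length 1, and let $T'$ be the 5-regular tree with edges of length 2. Both have entropy $\log 2$. The even levels of a rooted binary tree form a rooted 4-ary tree, and deleting a suitable finite subtree from $T$ leaves five rooted binary trees. So $T$ and $T'$ are roughly isometric. However, their finite quotients have no common cover, so $\Lambda>1$ in both directions by Theorem \ref{thm:classical}. In particular, the word ``invariant'' cannot be removed from Theorem \ref{thm:measured}.
\end{exmp}

The proof of Theorem \ref{thm:main} runs as follows. An embedding $\varphi$ gives an $(L,C)$-map $F$, but we have no control over $C$, so we cannot take a limit. We therefore replace the point $F(x)$ by a function $u_x$ on $X'$ that depends on $x$ in an exactly $L$-Lipschitz way, and we let $f(x)$ be the centre of $u_x$. The amount by which $x\mapsto u_x$ falls short of stretching a segment by $L$ is non-negative and superadditive along geodesics. Equality of entropies makes it small on average along a random geodesic, and a random geodesic follows every short segment with a definite frequency. It follows that $f$ is a rough isometry near most points, with a constant that depends only on the models. In the limit we get an invariant random rough isometry. Running the same argument on compositions of such maps shows that their constants do not accumulate, and so they generate the envelope.

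Section \ref{sec:straightening} contains the main estimate. Theorems \ref{thm:main} and \ref{thm:measured} are proved in Section \ref{sec:measured}, Theorem \ref{thm:LE} in Section \ref{sec:LE}, and Theorem \ref{thm:classical} in Section \ref{sec:classical}. The proof uses compactness, so it gives no explicit lower bound for $\Lambda-1$.

\bigskip
\section{Models and random maps}\label{sec:models}

In this section we fix notation and convert virtual embeddings into random maps. For background on hyperbolic spaces see \cite{BH}.

We often identify $\g\in\G$ with the point $\g o$, so that $d$ is also a pseudometric on $\G$, and we write $|p|=d(o,p)$ for $p\in X$. A constant is \emph{uniform} if it depends only on the two models. Choose $\delta$ so that the Gromov products in both spaces satisfy $(x|z)_w\geq\min\{(x|y)_w,(y|z)_w\}-\delta$. Equivalently,
\begin{equation}\label{fourpoint}
d(x,y)+d(z,w)\leq\max\{d(x,z)+d(y,w),\,d(x,w)+d(y,z)\}+2\delta.
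\end{equation}
We omit the subscript on Gromov products taken at the basepoint. If $c$ is a geodesic from $o$ to $q$ and $0\leq t\leq|q|$, then (\ref{fourpoint}) gives
\begin{equation}\label{neargeodesic}
d(p,c(t))\leq\max\{|p|-t,\;2(o|q)_p+t-|p|\}+2\delta.
\end{equation}
Taking $t=(p|q)$ shows that $p$ is within $(o|q)_p+2\delta$ of $c$.

Let $B_r=\{\g\mid|\g|\leq r\}$. Coornaert \cite{Coornaert} proved that there is a constant $\beta$ with
\begin{equation}\label{growth}
\beta^{-1}e^{hr}\leq\#B_r\leq\beta e^{hr}\qquad(r\geq0).
\end{equation}
We use the same $\beta$ for both models. For a suitable uniform $a$, each annulus $S_r=\{\g\mid r-a<|\g|\leq r\}$ with $r\geq0$ has at least $e^{hr}/2\beta$ elements. In particular $\sum_{\g}e^{-h|\g|}=\infty$.

The next lemma is well known, and goes back in spirit to \cite{AMS}.

\begin{lem}(Connectors)\label{lem:connectors}\\
Let $H\leqslant\G$ be non-elementary. There are a finite set $E\subset H$ and a constant $A\geq\max_{s\in E}|s|$ such that for all $g,k\in H$:
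\begin{enumerate}[(1)]
\item some $s\in E$ satisfies $|gsk|\geq|g|+|k|-A$;
\item some $s\in E$ satisfies $\ell(gs)\geq|g|-A$.
\end{enumerate}
\end{lem}
\begin{proof}
Take high powers $s_1,s_2,s_3$ of three independent loxodromics in $H$. We can arrange that the six points $s_i^{\pm1}$ have pairwise Gromov products at most $K$, and that $|s_i|>2K+4\delta$. Any point has Gromov product greater than $K+\delta$ with at most one of the six. So some $s=s_i$ satisfies $(g^{-1}|s)\leq K+\delta$ and $(s^{-1}|k)\leq K+\delta$.

Now consider a chain $x_0,\dots,x_n$ with $(x_{i-1}|x_{i+1})_{x_i}\leq K+\delta$, all of whose steps except possibly the first and last are longer than $2K+4\delta$. Induction gives $(x_0|x_{i+1})_{x_i}\leq K+2\delta$, so $d(x_0,x_n)\geq\sum d(x_i,x_{i+1})-2(n-1)(K+2\delta)$. For (1), apply this to $1,g,gs,gsk$. For (2), we may assume that $|g|>2K+4\delta$; take $k=g$ and apply it to $1,g,gs,gsg,\dots$.
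\end{proof}

\begin{defn}(Rough isometries)\\
A map $F:\G\to\G'$ is a \emph{$C$-rough embedding} if $|d'(Fx,Fy)-d(x,y)|\leq C$ for all $x,y$. It is a \emph{$C$-rough isometry} if in addition its image is $C$-dense. In that case it induces a homeomorphism $\partial F:\partial X\to\partial X'$.
\end{defn}

\begin{defn}(Invariant random maps)\\
Give the set of maps $\G\to\G'$ the topology of pointwise convergence. The groups $\G$ and $\G'$ act on it by pre- and post-composition with left translations. An \emph{invariant random map} is a Borel measure $m$ that is invariant under both actions and has $m\{F(1)=1\}=1$. It is an \emph{invariant random $(L,C)$-map} if almost every $F$ is an $(L,C)$-map. Invariant random rough embeddings and rough isometries are defined in the same way, again with one constant for almost all $F$.
\end{defn}

Call $F$ \emph{normalised} if $F(1)=1$. Probabilities and expectations refer to the restriction $\Prob$ of $m$ to the normalised maps. This measure is \emph{stationary}, meaning that it is invariant under
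$$F\mapsto F^\g,\qquad F^\g(x):=F(\g)^{-1}F(\g x).$$
Conversely, a stationary probability measure $\Prob$ gives the invariant random map $\sum_{\g'}\g'_*\Prob$. These objects are the randomorphisms of \cite{Monod}, and are closely related to the uniform measure equivalences of \cite{Shalom}.

\begin{lem}\label{lem:periodic}
Let $\G_0\leqslant\G$ have finite index, and let $\varphi:\G_0\to\G'$ be an injective homomorphism with $\ell'\circ\varphi\leq L\ell$. Then there is an invariant random $(L,C)$-map $\G\to\G'$ for some $C$, and $L\geq h/h'$.
\end{lem}
\begin{proof}
Apply Lemma \ref{lem:connectors}(2) to $\varphi(\G_0)$. For each $\g\in\G_0$ there is an element $s$ of a fixed finite subset of $\G_0$ with
$$|\varphi\g|'\leq\ell'(\varphi(\g s))+A\leq L|\g|+L|s|+A.$$
Choose representatives $t$ for the cosets $\G_0t$, including $1$, and put $F(\g t)=\varphi(\g)$ for $\g\in\G_0$. Then $F$ is a normalised $(L,C)$-map for some $C$. Since $F^\g$ depends only on $\G_0\g$, the uniform measure on the maps $F^\g$ is stationary. Finally $\#B_r\leq C\,\#B'_{Lr+C}$, so $h\leq Lh'$.
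\end{proof}

\bigskip
\section{Straightening}\label{sec:straightening}

Throughout this section $h=h'$. We show how to replace an invariant random $(L,C)$-map by one whose additive constant is uniform. The construction combines McShane's formula for extending Lipschitz functions with a circumcentre map, and related constructions appear in \cite{Biswas,GK}. We start with the circumcentre.

\begin{lem}(Centres)\label{lem:centre}\\
Let $u(z)=\sup_i\,[d'(p_i,z)+c_i]$ be a finite function on $X'$, and suppose $u(z_0)\leq\inf u+K$. Then for all $z$,
$$-(2K+4\delta+1)\leq u(z)-u(z_0)-d'(z_0,z)\leq0.$$
\end{lem}
\begin{proof}
The upper bound holds because $u$ is 1-Lipschitz. Put $r=d'(z_0,z)$ and $t=K+2\delta+1$. If $r\leq t$ then the lower bound follows from $u(z)\geq u(z_0)-K$. Otherwise let $w$ be the point at distance $t$ from $z_0$ on a geodesic to $z$. Applying (\ref{fourpoint}) to $p_i,w,z_0,z$ and taking the supremum over $i$ gives
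$$u(z_0)-K\leq u(w)\leq\max\{u(z_0)-t,\;u(z)-r+t\}+2\delta.$$
The first term of the maximum is too small, so $u(z)\geq u(z_0)+r-K-t-2\delta$.
\end{proof}

\begin{prop}(Straightening)\label{prop:straight}\\
There is a uniform constant $C_0$ with the following property. Let $F$ be an invariant random $(L,C)$-map with $1\leq L\leq2$. Then there is a map $f:\G\to\G'$, depending measurably and $(\G\times\G')$-equivariantly on $F$, such that for all $x,y,g\in\G$:
\begin{enumerate}[(1)]
\item $d'(Fx,fx)\leq C+C_0$;
\item $d'(fx,fy)\leq Ld(x,y)+C_0$;
\item $\Prob\big(d'(f(1),f(g))<|g|-C_0\big)\leq C_0(L-1)|g|e^{h|g|}$.
\end{enumerate}
\end{prop}

Note that $C$ does not appear in (2) or (3). By equivariance, $f$ is again an invariant random map.

\begin{proof}
The first step constructs $f$, along with a non-negative function called the defect. The second step bounds the defect on long random geodesics, the third counts how often these follow a given segment, and the fourth combines the two estimates.

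\begin{enumerate}[Step 1:]
\item For $p\in X$ and $z\in X'$ put
$$u_p(z):=\sup_{\g\in\G}\,\big[d'(F\g,z)-L\,d(\g,p)\big].$$
Since $F$ is an $(L,C)$-map, for $x\in\G$ we have
\begin{equation}\label{uF}
d'(Fx,z)\leq u_x(z)\leq d'(Fx,z)+C.
\end{equation}
Also $|u_p-u_q|\leq Ld(p,q)$, so all these functions are finite. Define a pseudometric on $X$ by
$$\rho(p,q):=\tfrac12\Big(\sup_z\,(u_p-u_q)(z)+\sup_z\,(u_q-u_p)(z)\Big).$$
Then $\rho\leq Ld$, with no additive error. Evaluating at $z=Fy$ and $z=Fx$ and using (\ref{uF}) gives
\begin{equation}\label{rhoF}
\rho(x,y)\geq d'(Fx,Fy)-C\qquad(x,y\in\G).
\end{equation}

Let $K=1+\operatorname{diam}(X'/\G')$, and fix an enumeration of $\G'$. Put $f(x)=F(x)k$, where $k$ is the first element with $u_x(F(x)k)\leq\inf u_x+K$. This choice is measurable and equivariant. By (\ref{uF}) we have $d'(Fx,fx)\leq u_x(fx)\leq C+K$, which is (1). By Lemma \ref{lem:centre}, the function $u_x$ is uniformly close to $d'(fx,\cdot)$ plus a constant. These constants cancel in the definition of $\rho$, so for a uniform $C_1$,
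\begin{equation}\label{rhof}
|\rho(x,y)-d'(fx,fy)|\leq C_1\qquad(x,y\in\G).
\end{equation}
This proves (2).

The \emph{defect} is $\theta(p,q):=Ld(p,q)-\rho(p,q)\geq0$. If $q$ lies on a geodesic from $p$ to $p'$, then the triangle inequality for $\rho$ gives $\theta(p,q)+\theta(q,p')\leq\theta(p,p')$. Let $\bar\theta(p,q)$ be the expected value of $\theta(p,q)$. It is also non-negative and superadditive along geodesics, and it is $\G$-invariant by stationarity.

\item Let $F$ be normalised. By (\ref{rhoF}), for $\g\in B_N$ we have
$$\theta(o,\g)\leq(L-1)N+\max\{N-|F\g|',0\}+C.$$
The fibres of $F$ have at most $C$ elements and $h=h'$. So by (\ref{growth}), the proportion of $\g\in B_N$ with $|F\g|'\leq N-t$ is at most $C\beta^2e^{-ht}$. Integrating over $t\geq0$ and taking expectations gives
\begin{equation}\label{upper}
\frac1{\#B_N}\sum_{\g\in B_N}\bar\theta(o,\g)\leq(L-1)N+C\beta^2/h+C.
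\end{equation}

\item Fix $g\in\G$ with $r:=|g|>0$, as (3) is trivial otherwise. Let $A$ be given by Lemma \ref{lem:connectors} for $H=\G$, and put $b=2a+4A$ and $C_2=a+5A+2\delta$. For each $\g$ choose a geodesic $c_\g$ from $o$ to $\g$. Say that $\g$ is \emph{$t$-good} if $t+r\leq|\g|$ and some $w\in\G$ satisfies
$$d(c_\g(t),w)\leq C_2,\qquad d(c_\g(t+r),wg)\leq C_2.$$

\begin{claim}
There is a uniform $\kappa>0$ such that, whenever $0\leq t\leq N-r-b$, the proportion of $t$-good elements in $B_N$ is at least $\kappa e^{-hr}$.
\end{claim}
\begin{claimproof}
Take $v\in S_t$ and $v'\in S_{N-t-r-2A}$. Two applications of Lemma \ref{lem:connectors}(1) give $s,s'\in E$ such that $\g=vsgs'v'$ satisfies
$$|vsg|\geq|v|+r-A,\qquad|\g|\geq|v|+r+|v'|-2A.$$
Hence $t+r\leq N-b\leq|\g|\leq N$. Put $w=vs$. Then $|w|$ and $|wg|$ are within $a+A$ of $t$ and $t+r$ respectively, and both $(o|\g)_w$ and $(o|\g)_{wg}$ are at most $2A$. So $\g$ is $t$-good by (\ref{neargeodesic}).

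There are at least $(2\beta)^{-2}e^{h(N-r-2A)}$ pairs $(v,v')$. Each $\g$ comes from a uniformly bounded number of them, because $w$ is close to $c_\g(t)$, and $w,s,s'$ determine the pair. The claim now follows from (\ref{growth}).
\end{claimproof}

\item Let $\eta$ be the infimum of $\bar\theta(p,q)$ over all $p,q$ with $d(p,o)\leq C_2$ and $d(q,g)\leq C_2$. If $\g$ is $t$-good, then $\bar\theta(c_\g(t),c_\g(t+r))\geq\eta$ by $\G$-invariance. The intervals $[t,t+r]$ with $t=0,r,2r,\dots$ do not overlap. So superadditivity, non-negativity and the claim give
$$\frac1{\#B_N}\sum_{\g\in B_N}\bar\theta(o,\g)\geq\Big\lfloor\frac{N-b}{r}\Big\rfloor\kappa e^{-hr}\eta.$$
Compare this with (\ref{upper}), divide by $N$ and let $N\to\infty$. The terms involving $C$ disappear, and we get $\eta\leq\kappa^{-1}(L-1)re^{hr}$.

Choose $C_0\geq C_1+6C_2+1$, and suppose that $d'(f(1),f(g))<r-C_0$. For any $p,q$ as above, (\ref{rhof}) and $\rho\leq2d$ give $\rho(p,q)\leq r-C_0+C_1+4C_2$, while $d(p,q)\geq r-2C_2$. Hence $\theta(p,q)\geq1$. Since $\theta\geq0$, the probability in (3) is at most $\bar\theta(p,q)$, and so it is at most $\eta$. Enlarging $C_0$ completes the proof.\qedhere
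\end{enumerate}
\end{proof}

The proposition will give us rough embeddings. Equality of entropies also makes them coarsely surjective.

\begin{lem}(Surjectivity)\label{lem:onto}\\
If $f$ is an invariant random $C$-rough embedding, then its image is almost surely $C'$-dense, where $C'$ depends only on $C$ and the models.
\end{lem}
\begin{proof}
Let $f$ be normalised. By stability of quasi-geodesics, there is $K$ depending only on $C$ and the models such that every geodesic between points of $f(\G)$ lies in the $K$-neighbourhood of $f(\G)$. Let $E,A$ be given by Lemma \ref{lem:connectors} for $\G'$, and put $C'=K+A+4\delta$. Fix $R>0$. Call $x\in\G$ \emph{bad} if there is $z=z(x)\in\G'$ with $d'(z,fx)\leq R$ and $d'(z,f(\G))>C'$.

For bad $x$ and any $v\in\G'$, put $w(x,v)=z(x)sv$, where $s\in E$ is chosen as in Lemma \ref{lem:connectors}(1). Then $(z(x)|w(x,v))\geq|z(x)|'-A$.

\begin{claim}
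The map $(x,v)\mapsto w(x,v)$ is at most $J$-to-one, where $J$ depends only on $R$, $C$ and the models.
\end{claim}
\begin{claimproof}
Suppose $w(x_1,v_1)=w(x_2,v_2)$. Write $z_i=z(x_i)$, and assume $|z_1|'\leq|z_2|'$. Then $(z_1|z_2)\geq|z_1|'-A-\delta$, and also $(z_2|fx_2)\geq|z_2|'-R$. If $|z_2|'\geq|z_1|'+R$, it follows that $(z_1|fx_2)\geq|z_1|'-A-2\delta$. Then $z_1$ is within $A+4\delta$ of a geodesic from $f(1)$ to $fx_2$, contradicting $d'(z_1,f(\G))>C'$. So $|z_2|'<|z_1|'+R$, which gives $d'(z_1,z_2)\leq R+2A+2\delta$. This bounds $d(x_1,x_2)$. Finally, $v$ is determined by $w(x,v)$, $x$ and $s$.
\end{claimproof}

If $|v|'\leq N-|x|-R-C$ then $|w(x,v)|'\leq N+A$. So the claim and (\ref{growth}) give
$$\sum_{\substack{x\text{ bad}\\|x|\leq N-R-C}}\beta^{-1}e^{h(N-|x|-R-C)}\leq J\beta e^{h(N+A)}.$$
Letting $N\to\infty$, we see that $\sum_{x\text{ bad}}e^{-h|x|}$ is bounded independently of $f$. By stationarity, every $x$ is bad with the same probability. Since $\sum_xe^{-h|x|}=\infty$, that probability is zero. This holds for every $R$, which proves the lemma.
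\end{proof}

\bigskip
\section{Measured version}\label{sec:measured}

We now prove Theorem \ref{thm:measured}. Theorem \ref{thm:main} follows from it by Lemma \ref{lem:periodic}.

\begin{proof}[Proof of Theorem \ref{thm:measured}]
A rough isometry is a $(1,C)$-map for some $C$, so (2) implies (3). We prove (1)$\Rightarrow$(2) in Step 1, (3)$\Rightarrow$(2) in Step 2, and (2)$\Rightarrow$(1) in Steps 3 and 4.

\begin{enumerate}[Step 1:]
\item Let $G$ be a common envelope, and choose a compact set $Q$ with $\iota'(\G')Q=G$. Given $g\in G$, choose $F(x)$ uniformly from the finite set $\{y\in\G'\mid g\iota(x)\in\iota'(y)Q\}$, independently for each $x\in\G$. By Definition \ref{defn:envelope}, $F$ is a rough isometry whose constant does not depend on these choices or on $g$. Now integrate over $g$ with respect to Haar measure, which is bi-invariant because $G$ contains a lattice. The resulting measure is $(\G\times\G')$-invariant, and gives finite positive mass to $\{F(1)=1\}$. Rescaling it proves (2).

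\item Assume (3). Apply Proposition \ref{prop:straight} with $L=1+1/n$, and let $\Prob_n$ be the law of the normalised map $f(1)^{-1}f$. These are stationary measures on the compact space of normalised maps satisfying $d'(fx,fy)\leq2d(x,y)+C_0$, so a subsequence converges weakly to a stationary measure. For each $g\in\G$, the value $f(g)$ is a locally constant function on this space. Hence parts (2) and (3) of the proposition show that, in the limit, $|f(g)|'$ is almost surely within $C_0$ of $|g|$. By stationarity the limit is an invariant random $C_0$-rough embedding, and by Lemma \ref{lem:onto} it is an invariant random rough isometry.

\item Assume (2). Let $\Sigma(\G,\G')$ be the union of the supports of all invariant random rough isometries $\G\to\G'$, and define $\Sigma$ similarly for the other ordered pairs of our two groups. These sets are non-empty once the claim below is proved. They consist of rough isometries, and are invariant under translations on both sides. The set $\Sigma(\G,\G)$ contains the left translations.

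\begin{claim}
\begin{enumerate}[(a)]
\item The sets $\Sigma$ are closed under composition.
\item Each element of a set $\Sigma$ has a coarse inverse in a set $\Sigma$.
\item There is a uniform $C_3$ such that each element of $\Sigma(\G,\G)$ is at bounded distance from a $C_3$-rough isometry.
\end{enumerate}
\end{claim}
\begin{claimproof}
For (a), let $F$ and $F'$ be independent, stationary and composable. Then
$$(F'\circ F)^\g=(F')^{F(\g)}\circ F^\g.$$
Conditionally on $F$, the map $(F')^{F(\g)}$ has the same law as $F'$. So $F'\circ F$ is stationary. Composition is continuous, so the support of its law contains all compositions of elements of the two supports. Maps that are not normalised are handled by translating.

For (b), let $m$ be an invariant random $C$-rough isometry. Given $F$, choose $\bar F(y)$ uniformly from $\{x\mid d'(Fx,y)\leq C\}$, independently for each $y$. Then $\bar F$ is a $3C$-rough isometry and a coarse inverse of $F$. This defines a non-zero invariant measure $\bar m$, and
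$$\bar m\{\bar F(1)=1\}\leq m\{|F(1)|'\leq C\}<\infty.$$
So $\bar m$ can be rescaled to an invariant random rough isometry. For finitely many $y$, the sets we choose from are locally constant in $F$. Hence if $F$ is in the support of $m$, then every possible $\bar F$ is in the support of $\bar m$.

For (c), let $m$ be an invariant random rough isometry $\G\to\G$, and apply Proposition \ref{prop:straight} with $L=1$. Then $f$ is almost surely a $C_0$-rough embedding, so by Lemma \ref{lem:onto} it is almost surely a $C_3$-rough isometry with $C_3$ uniform. Moreover $f$ is within a fixed distance $C'$ of $F$. The set of maps within distance $C'$ of some $C_3$-rough isometry is closed, by a diagonal argument. So it contains the support of $m$.
\end{claimproof}

Thus $G_0:=\{\partial F\mid F\in\Sigma(\G,\G)\}$ is a subgroup of $\Homeo(\partial X)$, and each of its elements is induced by a $C_3$-rough isometry. Fix $F\in\Sigma(\G,\G')$, with coarse inverse $\bar F\in\Sigma(\G',\G)$. We get homomorphisms from $\G$ and $\G'$ to $G_0$, given by
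$$\iota(\g)=\partial\g,\qquad\iota'(\g')=\partial(\bar F\circ\g'\circ F).$$

\item Let $G$ be the closure of $G_0$ in $\Homeo(\partial X)$. The check that $G$ is an envelope follows the pattern of \cite{Furman01}, and uses two standard facts. In both, $C$ is fixed.

First, the $C$-rough isometries $f:\G\to\G$ with $|f(1)|\leq r$ form a compact set, on which $f\mapsto\partial f$ is continuous. Second, there is a neighbourhood $V$ of the identity in $\Homeo(\partial X)$ such that $|f(1)|$ is bounded over all $C$-rough isometries with $\partial f\in V$. This is because $f$ coarsely preserves the centres of ideal triangles. Conjugating by elements of $\G$, it follows that two $C$-rough isometries with the same boundary map are at a distance bounded in terms of $C$.

If $f_n$ are $C_3$-rough isometries and $\partial f_n$ converges, then the second fact, applied to $\bar f_m\circ f_n$, shows that $|f_n(1)|$ is bounded. So by the first fact, every $g\in G$ is induced by a $C_3$-rough isometry $f_g$. The maps $f_g\circ f_k$ and $f_{gk}$ are uniformly close. Put $\|1\|=0$, and for $g\neq1$ put
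$$\|g\|=\max\{|f_g(1)|,|f_{g^{-1}}(1)|\}+K.$$
If $K$ is large then $D(g,k)=\|g^{-1}k\|$ is a left-invariant metric, and it differs from $d(f_g(1),f_k(1))$ by a bounded amount. Bounded sets are relatively compact by the first fact, and $V\cap G$ is bounded by the second. So $G$ is locally compact, and its compact sets are bounded.

Finally, $f_{\iota\g}(1)$ is within a fixed distance of $\g$, and $f_{\iota'\g'}(1)$ is within a fixed distance of $\bar F(\g'F(1))$. Since $\bar F$ is a rough isometry, this gives Definition \ref{defn:envelope}(2). It also shows that $\iota(\G)$ and $\iota'(\G')$ are coarsely dense in $G$, and hence cocompact.\qedhere
\end{enumerate}
\end{proof}

\bigskip
\section{Free groups and surface groups}\label{sec:LE}

In this section we prove Theorem \ref{thm:LE}. We use the following three results.

\begin{thm}(Straightening quasi-actions \cite{MSW,Hinkkanen,Markovic})\label{thm:quasi}\\
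A cobounded quasi-action on a bushy tree of bounded valence is quasi-conjugate to an action by automorphisms on another such tree. A cobounded quasi-action on $\Hy^2$ that preserves the orientation of the boundary is quasi-conjugate to an isometric action on $\Hy^2$.
\end{thm}

\begin{thm}(Symmetry-restricted Leighton's Theorem \cite{Shepherd})\label{thm:sym}\\
Let $H$ be a group of automorphisms of a locally finite tree $T$, and let $\G_1,\G_2\leqslant H$ act freely and cocompactly. For each $R\in\mathbb{N}$ there is $g\in\Aut(T)$, agreeing on each $R$-ball with some element of $H$, such that $g\G_1g^{-1}$ and $\G_2$ are commensurable.
\end{thm}

\begin{thm}(Ehrenpreis Conjecture \cite{KM})\label{thm:KM}\\
For any $\ep>0$, any two closed orientable hyperbolic surfaces have finite covers that are related by a $(1+\ep)$-quasiconformal homeomorphism.
\end{thm}

Such a homeomorphism changes the lengths of closed geodesics by a factor of at most $1+\ep$, by Wolpert's inequality \cite{Wolpert}.

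\begin{proof}[Proof of Theorem \ref{thm:LE}]
Clearly (3) implies (1), and (1) implies (2) by Theorem \ref{thm:main}. So let $(G,D)$ be a common envelope. We first move the problem to a tree or to $\Hy^2$, and then treat the two cases separately.

\begin{enumerate}[Step 1:]
\item The group $G$ acts isometrically on $(G,D)$, which is roughly isometric to $X$. By Theorem \ref{thm:quasi}, a subgroup $G^+$ of index at most 2 acts isometrically on a space $Y$, which is a locally finite tree or $\Hy^2$, and there is a coarsely equivariant quasi-isometry $q:Y\to(G,D)$. Let $H\leqslant\Isom(Y)$ be the image of $G^+$, and put $\Delta(y,y')=D(qy,qy')$. There is a constant $C$ such that:
\begin{enumerate}[(a)]
\item $|\Delta(ky,ky')-\Delta(y,y')|\leq C$ for all $k\in H$;
\item $C^{-1}d_Y-C\leq\Delta\leq Cd_Y+C$;
\item $\Delta(y,w)+\Delta(w,y')\leq\Delta(y,y')+C$ whenever $w$ lies on the geodesic $[y,y']$.
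\end{enumerate}
Property (c) follows from stability of quasi-geodesics in $X$.

The preimages of $G^+$ in $\G$ and $\G'$ act properly and cocompactly on $Y$, so they are virtually free groups or virtually surface groups. Choose torsion-free finite-index subgroups $\G_1$ and $\G_2$ of them. These act freely on $Y$, and we regard them as subgroups of $H$. By Definition \ref{defn:envelope}(2), for any $y\in Y$ the limit
\begin{equation}\label{stable}
\lim_{n\to\infty}\Delta(y,\g^ny)/n
\end{equation}
equals $\ell(\g)$ for $\g\in\G_1$, and equals $\ell'(\g)$ for $\g\in\G_2$.

\item Suppose that $Y$ is a tree, and let $g$ be given by Theorem \ref{thm:sym}. Cut the geodesic between two vertices $y,y'$ into $j\leq d_Y(y,y')/R+1$ pieces of length at most $R$. On each piece $g$ agrees with an element of $H$, so by (a) it changes the $\Delta$-distance between the endpoints by at most $C$. By (c) and the triangle inequality,
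$$|\Delta(gy,gy')-\Delta(y,y')|\leq2Cj.$$
Now let $\g\in\G_1\cap g^{-1}\G_2g$ and take $y'=\g^ny$. Using (b) and (\ref{stable}), we obtain
$$|\ell'(g\g g^{-1})-\ell(\g)|\leq\frac{2C^2}{R}\,\ell(\g).$$
Since $C$ does not depend on $R$, the models are almost commensurable.

\item Suppose that $Y=\Hy^2$. Then $H\leqslant\PSL_2(\mathbb{R})$ contains a lattice, so by the Borel Density Theorem it is discrete or dense. If it is discrete, then $\G_1\cap\G_2$ has finite index in both groups, and $\ell=\ell'$ on it by (\ref{stable}).

If $H$ is dense, then by (b) property (a) extends to all of $\PSL_2(\mathbb{R})$, with a larger constant. So $\Delta$ is at bounded distance from a function of $d_Y$. By (b) and (c), this function is asymptotic to $\lambda d_Y$ for some $\lambda>0$. Hence $\ell$ on $\G_1$ and $\ell'$ on $\G_2$ are both equal to $\lambda$ times hyperbolic translation length. Theorem \ref{thm:KM} applied to $\Hy^2/\G_1$ and $\Hy^2/\G_2$ finishes the proof.\qedhere
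\end{enumerate}
\end{proof}

\bigskip
\section{Graphs, surfaces and convex cores}\label{sec:classical}

For CAT($-1$) models, the bounded errors in a common envelope vanish at infinity. In this setting $\varrho(\xi,\zeta)=e^{-(\xi|\zeta)}$ is a metric on $\partial X$, and the Patterson--Sullivan measure $\nu$ is Ahlfors $h$-regular for it. The measure
$$\mu=\varrho^{-2h}\,\nu\otimes\nu$$
on pairs of distinct boundary points is $\G$-invariant and ergodic \cite{Bourdon,Roblin}. A homeomorphism between boundaries is \emph{M\"obius} if it preserves the cross-ratios defined by $\varrho$ and $\varrho'$. The last paragraph of the following proof is an argument of Sullivan \cite{Sullivan}.

\begin{prop}\label{prop:mobius}
If two CAT($-1$) models have a common envelope, then there is a M\"obius homeomorphism $\partial X\to\partial X'$.
\end{prop}
\begin{proof}
Both $X$ and $X'$ are roughly isometric to the envelope $G$, so $h=h'$. The group $G$ acts on both boundaries, extending the actions of $\G$ on $\partial X$ and of $\G'$ on $\partial X'$. There is also a $G$-equivariant bi-Lipschitz homeomorphism $\sigma:\partial X\to\partial X'$.

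Each $g\in G$ can be written as $\iota'(\g')k$ with $k$ in a fixed bounded set. The element $k$ acts on $\partial X'$ as the boundary map of a rough isometry with bounded constant that moves $o'$ a bounded distance. So it is bi-Lipschitz with a bounded constant. By Ahlfors regularity there is $K$ such that $K^{-1}\mu'\leq g_*\mu'\leq K\mu'$ for all $g\in G$. The least upper bound of the measures $g_*\mu'$ is $G$-invariant and lies between $\mu'$ and $K\mu'$. By ergodicity of $\G'$ it is a multiple of $\mu'$. Hence $\mu'$ is $G$-invariant.

It follows that $\sigma^*\mu'$ is $\G$-invariant. It is equivalent to $\mu$, so it is a multiple of $\mu$. If $j=d\sigma^*\nu'/d\nu$, this says that
$$\varrho'(\sigma\xi,\sigma\zeta)^{2h}=\text{const}\cdot j(\xi)j(\zeta)\,\varrho(\xi,\zeta)^{2h}$$
almost everywhere. So $\sigma$ preserves almost all cross-ratios, and by continuity it preserves all of them.
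\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:classical}]
If there is a common finite cover then $\Lambda(M,M')=1$, and for surfaces of the same constant curvature this follows from Theorem \ref{thm:KM}. Conversely, suppose that $\Lambda(M,M')=1$. Theorem \ref{thm:main} provides a common envelope.

\begin{enumerate}[{Case} 1:]
\item Suppose $M$ and $M'$ are graphs. By Proposition \ref{prop:mobius} the boundaries of the two trees are M\"obius equivalent. A M\"obius homeomorphism between the boundaries of geodesically complete trees extends to an isometry \cite{BS}. Take the branch points as vertices and colour each edge by its length. Leighton's Theorem for coloured graphs (see \cite[Section 3]{Shepherd}) then gives a common finite cover.

\item Suppose $M$ and $M'$ are surfaces. Step 3 of the proof of Theorem \ref{thm:LE} leaves two possibilities. Either $M$ and $M'$ have finite covers with the same marked length spectrum, or each has a finite cover with the marked length spectrum of a metric of curvature $-\lambda^{-2}$. A closed negatively curved surface is determined up to isometry by its marked length spectrum \cite{Otal,Croke}. So the first possibility gives a common finite cover, and the second gives constant curvature.

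\item Suppose $M$ and $M'$ are convex cores. Proposition \ref{prop:mobius} gives a M\"obius homeomorphism $\sigma$ between the limit sets. Represent limit points by null vectors in the hyperboloid model. Since $\sigma$ preserves cross-ratios, we can rescale these vectors so that $\sigma$ preserves their Lorentz products. Hence $\sigma$ extends to an isometry between the totally geodesic subspaces spanned by the limit sets. So we may assume that $\G,\G'\leqslant\Isom(\Hy^k)$ have the same limit set $Z$, and that $Z$ spans $\Hy^k$.

The stabiliser of $Z$ is a closed non-elementary subgroup that preserves no proper subspace. So it is discrete or contains the identity component of $\Isom(\Hy^k)$ \cite{CG}. If it is discrete, then $\G$ and $\G'$ have finite index in it, as both act cocompactly on the convex hull of $Z$. This gives a common finite cover. Otherwise $Z=\partial\Hy^k$, and $M$ and $M'$ are closed hyperbolic $k$-manifolds. If $k=2$ we are done. If $k\geq3$, choose an embedding of a finite-index subgroup of $\G$ in $\G'$, which exists because $\Lambda(M,M')<\infty$. Its image has cohomological dimension $k$, so has finite index, and Mostow rigidity gives a common finite cover.\qedhere
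\end{enumerate}
\end{proof}

\end{document}
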